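\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\sA}{\mathsf A}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{Virtual fibering in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed arithmetic hyperbolic manifold of large even dimension $n$ has a finite cover with a Morse map to the circle whose critical points all have index $n/2$. This answers the even-dimensional form of Thurston's virtual fibering question for these manifolds. For arithmetic manifolds of simplest type in large odd dimension, we reduce to the two middle indices.
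\end{abstract}

\maketitle

\section{Introduction}

A closed hyperbolic manifold $M$ of even dimension has $\chi(M)\neq0$, so it cannot fiber over the circle. The closest it can come is to carry a \emph{perfect} circle-valued Morse function, meaning one with exactly $|\chi(M)|$ critical points. Battista and Martelli \cite{BM} proposed the virtual existence of such a function as the even-dimensional form of Thurston's virtual fibering question, which Agol answered in dimension three \cite{Agol08,Agol13}.

\begin{theorem}\label{even}
There is a number $n_0$ with the following property. Let $M$ be a closed arithmetic hyperbolic manifold of even dimension $n\geq n_0$. Then there are a finite cover $M'\to M$ and a Morse map $M'\to S^1$ all of whose critical points have index $n/2$. In particular, this map is perfect.
\end{theorem}

In even dimensions every arithmetic hyperbolic manifold is of \emph{simplest type}, that is, defined by a quadratic form. In the next two theorems this is a hypothesis.

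\begin{theorem}\label{odd}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and of odd dimension $n\geq n_0$. Then some finite cover of $M$ has a Morse map to $S^1$ all of whose critical points have index $(n\pm1)/2$.
\end{theorem}

\begin{theorem}\label{FP}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and of any dimension $n\geq4$, and let $j=\lfloor n/2\rfloor-1$. Then a finite-index subgroup of $\pi_1M$ maps onto $\Z$ with kernel of type $FP_j$ over $\Z$. If $n\geq n_0$, the kernel may be taken of type $F_j$.
\end{theorem}

For even $n$ this value of $j$ is the best possible, since the middle $L^2$-Betti number is nonzero.

\begin{cor}\label{handles}
A manifold as in Theorem \ref{even} has finite covers $M_d$, with volume tending to infinity, which have handle decompositions with $|\chi(M_d)|+O(1)$ handles.
\end{cor}

{\bf Remark:} We do not prove virtual fibering in odd dimensions: the method does not cancel the two middle indices against each other. The number $n_0$ is absolute, but the proof gives a very large value, which we have not computed.

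Among real hyperbolic manifolds of dimension above three, fibrations and perfect Morse functions have come from explicit constructions in low dimensions. There are examples in dimension $4$ \cite{BM}, and cusped examples in dimensions $5$ \cite{IMM}, $6$ \cite{IM} and $7$ \cite{Guo}. In arbitrary dimension, the theorems of Kielak \cite{Kielak} and Fisher \cite{Fisher} give the first assertion of Theorem \ref{FP} with $\Q$ in place of $\Z$ \cite{LIMP}. Positive characteristic, integer coefficients and finite presentability are three further difficulties, discussed in \cite{Fisher,FIK,KielakICM}. Virtual specialness alone does not overcome the first \cite{AOS}. For complex hyperbolic manifolds, kernels with optimal finiteness properties were found by Llosa Isenrich and Py using Lefschetz theory \cite{LIP}, which is not available here.

The proof runs as follows. We seek a class in the first cohomology of a finite cover whose integral Novikov homology vanishes below the middle dimension. In Section \ref{expanding} we prove a form of Kielak's theorem which works modulo prime powers and controls supports. In Section \ref{integers} we use it to pass from fields to the integers. This step uses the vanishing of the $L^2$-homology of hypersurfaces, and it is the step which fails in the middle degrees when $n$ is odd.

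Sections \ref{folding} and \ref{vanishing} treat fields. A nonzero class would give a cycle of at least half the dimension in the sphere at infinity, lying in the set of ascending directions. Reflections in rational hyperplanes let us give this cycle any shape. We then make it cross a cycle of descending directions, which is impossible.

In Section \ref{random} we obtain a finitely presented kernel from a random, nearly harmonic $1$-form. Only there must $n$ be large. In Section \ref{conclusion} we reduce the Novikov complex to a single free module and realize it by a Morse map.

\section{Definitions}

Throughout, $n\geq4$ and $X$ is hyperbolic $n$-space in the ball model, with center $o$, boundary sphere $S$ and closure $\bar X$. The closed manifold $M$ is defined by an integral quadratic form $q$ over a totally real field $\mathbf k$. The form has signature $(n,1)$ at one place and is definite at the others. Since $M$ is closed and $n\geq 4$, we have $\mathbf k\neq\Q$.

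A \emph{wall} is a hyperplane of $X$ orthogonal to a vector defined over $\mathbf k$. Walls are dense among hyperplanes, and the reflection in a wall commensurates $\pi_1M$. The stabilizer of a wall in $\pi_1M$ acts cocompactly on it and is separable \cite{Millson,BHW}. Suppose that $\Gamma<\pi_1M$ has finite index and that a wall projects to an embedded co-oriented hypersurface in $X/\Gamma$. We call the dual homomorphism $\Gamma\to\Z$ a \emph{wall class}. On a finite-index subgroup it restricts to a sum of wall classes.

By \cite{BHW}, or by \cite{Agol13}, some orientation-preserving finite-index subgroup $\Gamma_*<\pi_1M$ acts freely, with special quotient, on the cube complex dual to finitely many orbits of walls. By a \emph{lattice} we mean a finite-index subgroup of $\Gamma_*$. The next lemma is Agol's RFRS condition \cite{Agol08}, with wall classes only.

\begin{lemma}\label{tower}
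A lattice $\Gamma$ has finite-index normal subgroups $\Gamma=\Gamma_1\geq\Gamma_2\geq\cdots$ with trivial intersection, and sums of wall classes $\chi_j\colon\Gamma_j\to\Z$, with the following property. The groups $N_0=\Gamma$ and $N_j=N_{j-1}\cap\ker\chi_j$ satisfy $N_{j-1}\leq\Gamma_j$, and infinitely many of them are normal in $\Gamma$.
\end{lemma}

\begin{proof}
The special cube complex maps locally isometrically to the Salvetti complex of a right-angled Artin group $\mathcal A$ \cite{HW}. In finite covers, classes dual to hyperplanes pull back to sums of wall classes. Let $\mathcal A_0=\mathcal A$, and let $\mathcal A_{k+1}$ be the subgroup of $\mathcal A_k$ on which all hyperplane classes of the corresponding cover are even. These subgroups are normal. List the hyperplane classes of $\mathcal A_0$, then those of $\mathcal A_1$, and so on, and restrict to $\Gamma$. It remains to see that $\bigcap\mathcal A_k=1$.

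Otherwise, choose a nontrivial element of the intersection involving a minimal set of generators. Subject to this, choose it with the fewest occurrences of a fixed generator $v$ in that set. A reduced word for it crosses each hyperplane of each cover an even number of times. So two of its $v$-edges are dual to the same hyperplane in every cover. The subword $u$ joining their endpoints on one side of this hyperplane lies in $\mathcal A_k\langle\operatorname{lk}v\rangle$ for all $k$. We can choose the side so that $u$ omits at least one of the two edges.

Let $\rho$ be the retraction to $\langle\operatorname{lk}v\rangle$. It pulls hyperplane classes back to sums of hyperplane classes, so $\rho(\mathcal A_k)\leq\mathcal A_k$ by induction. Thus $u\rho(u)^{-1}\in\bigcap\mathcal A_k$, and this element is trivial by minimality. The two edges are then dual to the same hyperplane in the universal cover, so the word was not reduced.
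\end{proof}

\begin{definition}
Let $\V$ be the union of the spaces $H^1(\Gamma;\Q)$ over all lattices, under restriction. Its elements are \emph{characters}. Let $\V_w\subset\V$ be the span of the wall classes. A subset of $\V$ is \emph{open} if it meets each $H^1(\Gamma;\Q)$ in an open set.

A \emph{height} for $\varphi\in\V$ is a Lipschitz function $h\colon X\to\R$ with $h(\gamma x)=h(x)+\varphi(\gamma)$ for all $\gamma$ in some lattice. A unit speed path $c$ is \emph{$L$-ascending} if
\[
h(c(t))-h(c(s))\geq (t-s)/L-L\qquad\text{for all }s\leq t,
\]
and \emph{$L$-monotone} if the left side is always at least $-L$.
\end{definition}

Two heights for $\varphi$ differ by a bounded function, so the choice affects only $L$. We will use three facts, in which $L'$ is independent of the paths.

\begin{enumerate}
\item[(a)] An $L$-ascending path is a uniform quasigeodesic. By the Morse lemma, the geodesic with the same endpoints is $L'$-ascending. It is also uniformly monotone for any other height for which the path is.
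\item[(b)] A concatenation of two $L$-ascending paths is $2L$-ascending. A concatenation of any number of them, each raising $h$ by at least a fixed $\delta>0$, is $L'$-ascending. Indeed, the length of each piece is at most $L(1+L/\delta)$ times its rise.
\item[(c)] An $L$-ascending path for $h$ is $2L$-ascending for $h'$ if $h-h'$ is $1/(2L)$-Lipschitz.
\end{enumerate}

\begin{definition}
Identify a lattice $\Gamma$ with the orbit $\Gamma o$. An \emph{operator} over a commutative ring $R$ is a function $x\colon\Gamma\times\Gamma\to R$ which is invariant under left translation by some finite-index subgroup. It is \emph{$\varphi$-tame} if the geodesics from $g$ to $g'$ with $x(g,g')\neq0$ are uniformly ascending.
\end{definition}

By (a) and (b), tame operators form a ring under matrix multiplication. It contains $R\Gamma$, acting by right multiplication. By (c), a $\varphi$-tame operator is tame for an open set of characters.

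The Novikov ring $\widehat{R\Gamma}^\varphi$ consists of the series with finitely many terms below each value of $\varphi$. Tame operators act on it. A matrix over it is \emph{positive} if $\varphi>0$ on the support of each entry.

By a \emph{complex} we mean a nonnegatively graded complex $C$ of finitely generated free $\Z\Gamma$-modules. We write
\[
H_i(C;R,\varphi)=H_i(\widehat{R\Gamma}^\varphi\otimes_{\Z\Gamma} C).
\]
This does not change when $\Gamma$ is replaced by a smaller lattice. Truncating a chain contraction shows that it vanishes for all $i\leq j$ if and only if there is a map $s$ over $R\Gamma$ with
\begin{equation}\label{sikorav}
\partial s+s\partial=1-P\quad\text{in degrees}\leq j,\qquad P\text{ positive}.
\end{equation}
Hence this vanishing is an open condition on $\varphi$. By (b), the contraction may be taken tame.

For a prime field $\F$, let $D_{\F\Gamma}$ be the \emph{Hughes-free division ring} of $\F\Gamma$ \cite{JZ}. For $H\leq\Gamma$, let $D_{\F H}$ be the division subring generated by $\F H$. The defining property is that $\F\Gamma$ generates $D_{\F\Gamma}$, and that whenever $H=N\rtimes\langle t\rangle$ with $t\neq1$, the powers of $t$ are linearly independent over $D_{\F N}$. Hughes proved that this determines $D_{\F\Gamma}$ up to isomorphism over $\F\Gamma$ \cite{Hughes}.

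If $\Delta\leq\Gamma$ has finite index, coset representatives form a basis of $D_{\F\Gamma}$ over $D_{\F\Delta}$; see \cite[Section 2]{Fisher}. The dimension of $H_i(H;D_{\Q H})$ is the $L^2$-Betti number $b^{(2)}_i(H)$ \cite{JZLA}. For a closed hyperbolic $d$-manifold, this number vanishes unless $i=d/2$ \cite{Dodziuk}.

\section{Expanding fractions}\label{expanding}

In this section we expand elements of $D_{\F\Gamma}$ as tame operators. Over a field, and without the restriction to wall classes, the result is essentially that of \cite{Kielak,JZ}. The use of orders follows the idea of Okun and Schreve \cite{OS}.

Fix a lattice $\Gamma$ and a homomorphism $\varphi\colon\Gamma\to\Z$. Take the data of Lemma \ref{tower}, put $\Gamma_0=\Gamma$ and $\chi_0=\varphi$, and replace each $N_j$ by $N_j\cap\ker\varphi$. Choose heights $h_j$ for $\chi_j$ which are $\Gamma_j$-equivariant and integer-valued on $\Gamma$.

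Order $\Gamma$ lexicographically by $(h_0,h_1,\dots)$. If $h_0,\dots,h_{j-1}$ agree on $g$ and $g'$, then $g'g^{-1}\in N_{j-1}$, and so $h_j(g')-h_j(g)=\chi_j(g'g^{-1})$. The order is therefore total and invariant under right multiplication. When $N_l$ is normal, it descends to the poly-$\Z$ group $Q_l=\Gamma/N_l$.

For a positive integer $\Theta$, put
\[
f_{l,\Theta}=\sum_{j=0}^l\Theta^{-j}h_j .
\]
Its character $\varphi_{l,\Theta}$ lies in $\varphi+\V_w$, and tends to $\varphi$ in $H^1(\Gamma_l;\Q)$ as $\Theta\to\infty$.

\begin{definition}
An operator is \emph{admissible} if it is invariant under some $\Gamma_j$ and, for some $l$ and $\Theta$, the geodesics in its support are uniformly monotone for $f_{0,\Theta},\dots,f_{l,\Theta}$ and uniformly ascending for $f_{l,\Theta}$.
\end{definition}

If $\Theta'>\Theta$ and $\theta=\Theta/\Theta'$, then
\begin{equation}\label{convex}
f_{l,\Theta'}=\sum_{j<l}(\theta^j-\theta^{j+1})f_{j,\Theta}+\theta^lf_{l,\Theta}.
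\end{equation}
So in the definition we may increase $\Theta$. By (c) we may also increase $l$, provided that we then take $\Theta$ large. It follows that admissible operators form a ring. Moreover, any finitely many of them are $\varphi_{l,\Theta}$-tame for some $l$ and all large $\Theta$.

\begin{lemma}\label{geometric}
Let $u$ be admissible, with $u(g,g')=0$ unless $g<g'$. Then $\sum_{k\geq0}u^k$ is an admissible inverse of $1-u$.
\end{lemma}

\begin{proof}
Only finitely many orbits of pairs in the support of $u$ have $h_j(g)=h_j(g')$ for all $j\leq l$. After increasing $l$, there are none. Consider a pair in the support, and let $i$ be the first index with $h_i(g)\neq h_i(g')$. The increment of $f_{j,\Theta}$ is zero for $j<i$, at least $\Theta^{-i}$ for $j=i$, and uniformly bounded below for $j>i$.

By \eqref{convex}, for large $\Theta'$ all the increments of $f_{0,\Theta'},\dots,f_{l,\Theta'}$ are nonnegative, and those of $f_{l,\Theta'}$ are bounded away from zero. Now apply (a) and (b).
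\end{proof}

\begin{proposition}\label{expand}
\mbox{}
\begin{enumerate}
\item For each prime field $\F$, the inclusion of $\F\Gamma$ in the admissible operators extends to $D_{\F\Gamma}$.
\item For each prime $p$, there is a ring $\mathcal O_p\supset\Z\Gamma$ of functions $\Gamma\times\Gamma\to\Z_p$, each admissible modulo every power of $p$, such that the inclusion of $\Q\Gamma$ in $\mathcal O_p[1/p]$ extends to $D_{\Q\Gamma}$.
\end{enumerate}
In both cases, the division ring of a subgroup $N$ maps to functions supported on pairs $(g,g')$ with $g'\in gN$.
\end{proposition}

\begin{proof}
Let $R$ be $\Q$ or $\Z/p^r$. We call an element \emph{regular} if it is nonzero in the first case, and nonzero modulo $p$ in the second.

The regular elements of $RQ_l$ form an Ore set. Indeed, $\Z Q_l$ is a Noetherian domain. In an equation $ds=at$ with $a$ regular modulo $p$, any factor $p$ of $s$ also divides $t$, since $\F_pQ_l$ is a domain, and so it can be cancelled.

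Let $x$ be admissible, with $l$ large and $N_l$ normal. Summing each row over cosets of $N_l$ gives a matrix $\bar x$ indexed by $Q_l$. The sums are finite, and $x\mapsto\bar x$ respects products. Call $x$ \emph{rational} if, for all such sufficiently large $l$, we have $\bar xa=b$ for some $a,b\in RQ_l$ with $a$ regular. By the Ore condition, rational operators form a ring.

{\bf Claim:} A regular rational operator $x$ has a rational inverse.

Suppose first that $R$ is a field. On the support of a nonzero row $x(g,\cdot)$, minimize $f_{0,\Theta},\dots,f_{l,\Theta}$ in turn. These functions are discrete and bounded below there, and the last is proper, so a finite set remains. There are finitely many orbits of rows, so after increasing $l$ a single element $\lambda(g)$ remains. It is the least element of the row. The map $\lambda$ commutes with $\Gamma_l$, and covers the map $\bar\lambda$ which gives the least elements of the rows of $\bar x$.

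For nonzero $a\in RQ_l$, let $\lambda_a(g)=\min(g\operatorname{supp}a)$. This is a minimum of strictly increasing maps, so it is strictly increasing. Thus multiplication by $a$ takes a row with least element $g$ to a row with least element $\lambda_a(g)$.

The equation $\bar xa=b$ now shows that $b\neq0$, that all rows of $x$ are nonzero, and that $\lambda_a\circ\bar\lambda=\lambda_b$. Hence $\bar\lambda$ is injective, and so is $\lambda$. Since $\Gamma_l$ acts freely with finitely many orbits, $\lambda$ is bijective. Let $x_0$ be the restriction of $x$ to the graph of $\lambda$. Then $x_0$ is invertible and $x_0^{-1}x=1-u$, with $u$ as in Lemma \ref{geometric}. So $x$ has an admissible inverse, which is rational because $\bar x^{-1}b=a$.

For $R=\Z/p^r$, lift the inverse modulo $p$ and correct it by a finite geometric series. This proves the claim.

Thus the rational operators over $\F$ form a division ring. Let $\mathcal O_p$ be the inverse limit of the rings of rational operators over $\Z/p^r$. If $x\in\mathcal O_p$ vanishes modulo $p$, then $x/p\in\mathcal O_p$. So each nonzero element is a power of $p$ times a unit, and $\mathcal O_p[1/p]$ is a division ring.

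In either ring, the elements supported on pairs with $g'\in gN$ are block diagonal, so they form a division subring. Its translates by distinct cosets of $N$ have disjoint supports. The division subring generated by the group algebra is therefore Hughes-free, and Hughes' theorem completes the proof.
\end{proof}

We use part (1) as follows. Given any open set of characters and finitely many elements of $D_{\F\Gamma}$, we may pass to a smaller lattice and \emph{expand} these elements as tame operators for some character in the set. Algebraic identities between them are preserved. If the open set meets $\V_w$, the character may be taken in $\V_w$.

\section{From fields to the integers}\label{integers}

Novikov homology may vanish over every field and not over $\Z$. For instance, $2+3t$ is invertible in $\F((t))$ for each $\F$, but not in $\Z((t))$. For abelian groups, the theory of Bieri and Groves \cite{BG} shows that this does not happen for generic characters when the homology has support of codimension at least two. Condition (2) below plays that role here.

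\begin{proposition}\label{integral}
Let $C$ be a complex over $\Z\Gamma$, and let $\varphi\colon\Gamma\to\Z$ be nonzero, with kernel $K$. Suppose that the following complexes are exact in degrees at most $j$:
\begin{enumerate}
\item $\widehat{\Q\Gamma}^\varphi\otimes_{\Z\Gamma} C$;
\item $D_{\Q K}\otimes_{\Z K}C$;
\item $D_{\F_p\Gamma}\otimes_{\Z\Gamma} C$, for every prime $p$.
\end{enumerate}
Then each neighborhood of $\varphi$ contains a character $\varphi'\in\varphi+\V_w$ with $H_i(C;\Z,\varphi')=0$ for $i\leq j$.
\end{proposition}

\begin{proof}
All identities below are in degrees at most $j$. Clearing denominators in \eqref{sikorav} gives an integer $N\geq1$ and a positive matrix $P$ over $\Z\Gamma$ such that $N-P$ is null-homotopic over $\Z\Gamma$.

Write $\Gamma=K\rtimes\langle t\rangle$. The complex in (2) is free over the skew Laurent polynomial ring $D_{\Q K}[t^{\pm1}]\subset D_{\Q\Gamma}$. So there is a map $s$ over this ring with $\partial s+s\partial=1$. Choose an integer $T\geq0$ which bounds the total amount by which a term of $s$ and a term of $\partial$ can lower $\varphi$.

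For each prime $p$ dividing $N$, view $s$ over $\mathcal O_p[1/p]$. Choose $c$ so that $N^cs$ has entries in $\mathcal O_p$ for all these primes, and put $r=c+T+1$. By the Chinese remainder theorem, there is a matrix $s'$ of admissible operators over $\Z$ which agrees with each of these expansions of $N^cs$ modulo $N^r$. We take its support in the union of the supports of the reductions. Then
\[
\partial s'+s'\partial=N^c+N^rY,
\]
where $Y$ is admissible and integral, and lowers $\varphi$ by at most $T$. The point is that $T$ was fixed before $r$.

The composite $u=P^{T+1}Y$ strictly raises $\varphi$. The proof of Lemma \ref{geometric} applies to matrices, so $\sum(-u)^k$ is an admissible inverse of $1+u$. By (3), there are also admissible contractions over $\F_p$ for the primes dividing $N$. Choose $\varphi'=\varphi_{l,\Theta}$ in the given neighborhood so that all these operators are tame and the series converges. Let $\hat C$ be the integral Novikov complex for $\varphi'$.

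Let $z$ be a cycle in $\hat C$ of degree $i\leq j$. Then $(N^c+N^rY)z$ is a boundary. So $Yz$ is a cycle, and $N^{T+1}Yz$ is homologous to $P^{T+1}Yz$. Thus $N^c(1+u)z$ is a boundary. Since $1+u$ is a bijection on cycles, $N^c$ annihilates $H_i(\hat C)$.

For $p$ dividing $N$, the group $H_i(\hat C)/p$ embeds in $H_i(C;\F_p,\varphi')=0$. Hence $H_i(\hat C)=N^cH_i(\hat C)=0$.
\end{proof}

For the chain complex of $X$, walls supply condition (2). The first step of the next proof is close to an estimate of Chen \cite{Chen}.

\begin{lemma}\label{null}
Let $\varphi\colon\Gamma\to\Z$ be a nonzero rational combination of wall classes of $\Gamma$. Then $b^{(2)}_i(\ker\varphi)=0$ whenever $2i+2\leq n$.
\end{lemma}

\begin{proof}
Suppose first that $\varphi$ is a wall class. Consider the action of $\Gamma$ on the dual tree, and take homology with coefficients in $D_{\Q\Gamma}$. In the stated degrees, the homology of $\Gamma$ and of the edge groups vanishes by \cite{Dodziuk}. By the Mayer--Vietoris sequence, so does the homology of the vertex groups. All these stabilizers lie in $\ker\varphi$, and the Mayer--Vietoris sequence for $\ker\varphi$ gives the result.

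It remains to show that if the conclusion holds for independent $\varphi$ and $\psi$, then it holds for their nonzero combinations. Let $L=\ker\varphi\cap\ker\psi$. The module $H=H_i(L;D_{\Q L})$ is finitely generated over the Noetherian crossed product $D_{\Q L}*(\Gamma/L)$. If $L<K<\Gamma$ and $K/L=\langle a\rangle$, then $D_{\Q K}$ is the Ore field of $D_{\Q L}[a^{\pm1}]$. So $b^{(2)}_i(K)=0$ if and only if $H$ is torsion over $D_{\Q L}[a^{\pm1}]$.

By hypothesis this holds for two elements $a,b$ which generate a finite-index subgroup of $\Gamma/L\cong\Z^2$. For $x\in H$, the elements $a^kb^lx$ then satisfy linear recurrences of bounded length in $k$ and in $l$. Hence $H$ has finite dimension over $D_{\Q L}$, and is torsion in every direction.
\end{proof}

\section{Folding ascending cycles}\label{folding}

Fix a prime field $\F$ and a degree $i\geq1$. Cohomology in this section has coefficients in $\F$. Triangulations of $X$ are geodesic and invariant under a lattice, and contain as subcomplexes the finitely many orbits of walls under discussion. A cochain is \emph{tame} if the geodesics from $o$ to its support are uniformly ascending. This does not depend on the base point.

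We write cochains as rows of functions on $\Gamma$, indexed by orbits of simplices. The coboundary is then a matrix over $\F\Gamma$, and matrices of tame operators act on tame cochains.

\begin{definition}
Let $f\colon Y\to S$ be a map from a finite complex, and let $\lambda\in\tilde H^{i-1}(Y)$. A character \emph{realizes} $(f,\lambda)$ if there are a closed set $Z\subset X$ and a class
\[
u\in H^i(X,X-Z)\cong\tilde H^{i-1}(\bar X-\bar Z)
\]
such that the geodesics from $o$ to $Z$ are uniformly ascending, $f(Y)$ misses $\bar Z$, and $f^*u=\lambda$. The pair is \emph{realized} if some character realizes it.
\end{definition}

In any triangulation we can represent $u$ by a tame cocycle $\alpha$ supported on the simplices which meet $Z$. Its \emph{limit set} $\Lambda(\alpha)$ is the set of points of $S$ at which its support accumulates. The value of $\lambda$ on a cycle $z$ is $\alpha(d)$, where $d$ is a finite chain bounded by a copy of $f(z)$ pushed slightly into $X$. One may think of $\Lambda(\alpha)$ as a cycle of codimension $i$ in $S$, and of $\lambda$ as a linking number.

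Our first lemma clears a cocycle off all but one wall of an orbit.

\begin{lemma}\label{clear}
Let $\alpha$ be a tame $i$-cocycle which vanishes on a subcomplex $\mathcal P$ invariant under a lattice. Let $W$ be a wall, and let $\epsilon>0$. Then there are a lattice $\Delta'$ and a cocycle $\alpha'$, tame for some character, such that
\begin{enumerate}
\item $\alpha'$ vanishes on $\mathcal P$ and on $\Delta'W-W$, and agrees with $\alpha$ on $W$;
\item $\alpha-\alpha'$ is supported within Euclidean distance $\epsilon$ of $\Lambda(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a lattice $\Gamma$ preserving $\mathcal P$, under which the translates of $W$ are disjoint. Let $\Gamma_W$ be the stabilizer of $W$, and let $A$ be the matrix of $\beta\mapsto(\delta\beta,\beta|_{\mathcal P})$. For a lattice $\Delta$ with $\Gamma_W\leq\Delta\leq\Gamma$, let $\rho(\Delta)$ be the dimension over $D_{\F\Delta}$ of the image of $\ker A$ under restriction to $\Delta W$. This is an integer, bounded by the number of $\Gamma_W$-orbits of $i$-simplices in $W$.

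If $\Gamma_W\leq\Delta'\leq\Delta$, then $\Delta W$ is a disjoint union of $[\Delta:\Delta']$ translates of $\Delta'W$. Work over the division ring of a finite-index normal subgroup of $\Gamma$ contained in $\Delta'$. The image of $\ker A$ on $\Delta W$ is a subspace of the product of its images on these translates. Comparing dimensions gives $\rho(\Delta)\leq\rho(\Delta')$, with equality only if the subspace is the whole product.

Fix $\Delta$ with $\rho(\Delta)$ maximal. Let $B$ and $B'$ be the matrices of
\[
\beta\mapsto(\beta A,\ \beta|_{\Delta W})\qquad\text{and}\qquad\beta\mapsto(0,\ \beta|_{\Delta'W}),
\]
where the last cochain is extended by zero to $\Delta W$. We have shown that for every $\Delta'$, the matrix $B'$ maps $\ker A$ into the image of $B$. So $B'=AZ_1+Z_2B$ for some matrices $Z_1,Z_2$ over a division ring.

Choose $B^+$ over $D_{\F\Delta}$ with $BB^+B=B$. Expand it for a character for which $\alpha$ is still tame. This choice does not depend on $\Delta'$. For each $\Delta'$, expand $Z_1$ and $Z_2$ for a character for which $\alpha$ and $B^+$ are still tame. Then $y=\alpha B'=\alpha Z_2B$ satisfies
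\[
yB^+B=y.
\]
By separability we can let $\Delta'$ decrease to $\Gamma_W$. Each value of $yB^+B$ involves only finitely many simplices of the support of $\alpha$, so the identity also holds for $(0,\alpha|_W)$. By subtraction, it holds for $y=(0,\alpha|_{\Delta'W-W})$.

With this $y$, put $\alpha'=\alpha-yB^+$. Then (1) holds. A simplex in the support of $yB^+$ is reached from $o$ by two ascending geodesics, which meet at a simplex of $\operatorname{supp}\alpha$ in $\Delta'W-W$. Together they form a quasigeodesic, with constants independent of $\Delta'$. When $\Delta'$ is small, the meeting point is far from $o$. It is then close, in the Euclidean metric, both to the endpoint and to $\Lambda(\alpha)$. This gives (2).
\end{proof}

\begin{lemma}\label{transfer}
If $(f,\lambda)$ is realized, then the characters which realize it form an open dense subset of $\V$.
\end{lemma}

\begin{proof}
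Openness follows from (c). Choose closed half-spaces $H_1,\dots,H_k$, bounded by walls $W_1,\dots,W_k$, whose closures miss $\bar Z$ and whose open balls at infinity cover $f(Y)$. In a fine triangulation, $\alpha$ vanishes on $\bigcup H_s$.

Choose finite chains $d_1,\dots,d_b$, with boundary in $\bigcup H_s$, which compute linking numbers with a basis of $\tilde H_{i-1}(Y)$. Discard their simplices which lie in $\bigcup H_s$. Apply Lemma \ref{clear} to $W_1,\dots,W_k$ in turn, with small $\epsilon$, adding each orbit to $\mathcal P$. We may then assume that $\alpha$ vanishes on $\mathcal P=\Gamma(W_1\cup\dots\cup W_k)$ for some lattice $\Gamma$. The numbers $\alpha(d_s)$ have not changed.

Let $A$ be as in the last proof, choose $A^+$ with $AA^+A=A$, and put $\Pi=1-AA^+$. Expand $\Pi$ for a character $\psi$ in any prescribed nonempty open set. Its rows are $\psi$-tame cocycles which vanish on $\mathcal P$. We claim that some finite combination $\beta$ of these rows has $\beta(d_s)=\alpha(d_s)$ for all $s$.

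If not, some combination $d$ of the $d_s$ is annihilated by every row, while $\alpha(d)\neq0$. View $d$ as a column over $\F\Gamma$. The entries of $\Pi d$ are elements of $D_{\F\Gamma}$ whose operators have a zero column. They are not invertible, so they are zero. Thus $d=A(A^+d)$. Expanding $A^+d$ for a character for which $\alpha$ is tame gives $\alpha(d)=0$, a contradiction.

Since $\beta$ vanishes on the walls $W_s$, it remains a cocycle when we replace it by zero on $\bigcup H_s$. The result shows that $\psi$ realizes $(f,\lambda)$.
\end{proof}

Let $H$ be a half-space bounded by a wall $W$, and let $r$ be the reflection in $W$. The \emph{fold} $\Phi\colon\bar X\to\bar H$ is the identity on $\bar H$ and is $r$ elsewhere.

\begin{lemma}\label{fold}
If $(\Phi\circ f,\lambda)$ is realized, then so is $(f,\lambda)$.
\end{lemma}

\begin{proof}
By Lemma \ref{clear}, the first pair is realized by a cocycle $\alpha$ which vanishes on $\Delta W-W$ for some lattice $\Delta$. Let $h$ be a height for which $\alpha$ is tame. Shrinking $\Delta$, we may assume that $r$ normalizes $\Delta$, that $h$ is $\Delta$-equivariant, and that the translates of $W$ are disjoint.

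Let $\Omega$ be the closure of the component of $H-\Delta W$ adjacent to $W$. The cochain $\alpha^+$ which equals $\alpha$ on $\Omega$ and is zero elsewhere is a cocycle on $H$. The limit set of $\Phi^*\alpha^+$ misses $f(Y)$. If $\Delta$ is small enough, then $\Omega$ contains the folded images of the finitely many chains used to compute linking numbers with $f$. So $\Phi^*\alpha^+$ has linking class $\lambda$.

We must find a character for which it is tame. The reflections in the boundary walls of $\Omega$ generate a group $G_\Omega$ with strict fundamental domain $\Omega$. Let $\Psi\colon X\to\Omega$ be the quotient map. The group $G_\Omega\rtimes\operatorname{Stab}_\Delta(\Omega)$ is a cocompact subgroup of the discrete group $\langle\Delta,r\rangle$, so it contains a lattice. Hence $h\circ\Psi$ is a height. It equals $h\circ\Phi$ on $\Omega\cup r\Omega$. Since $\Omega$ is convex, taking the base point in $W$ shows that $\Phi^*\alpha^+$ is tame for this height.
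\end{proof}

Since walls are dense, folds are enough to produce arbitrary isotopies.

\begin{lemma}\label{isotopy}
Let $U\subset S$ be a compact smooth submanifold of codimension zero, and let $g_t$ be a smooth isotopy of $S$. If $(g_0|_U,\lambda)$ is realized, then so is $(g_1|_U,\lambda)$.
\end{lemma}

\begin{proof}
We first show that a class realized on $U$ is realized on the union of $U$ with any outer collar. Write the intermediate domains as $U^c=\{\eta\leq c\}$ for $0\leq c\leq1$, where the smooth function $\eta$ has no critical values in $[0,1]$. The set of $c$ for which the class is realized on $U^c$ is an open initial interval. Suppose that $c$ is the first value outside it.

For $x\in\partial U^c$, take a small round ball externally tangent to $U^c$ at $x$, and move it very slightly inward. Perturb it so that its boundary is the sphere at infinity of a wall. We get an open ball $B_x$ containing $x$, such that inversion moves each point of $B_x\cap U^c$ along a short radial arc on which $\eta$ strictly decreases. The fold onto the complement of $B_x$ thus maps $U^c$ to itself, does not increase $\eta$ there, and is homotopic to the identity in $U^c$.

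Finitely many of these balls cover $\partial U^c$. The composite of their folds maps $U^c$ into $U^{c'}$ for some $c'<c$. By Lemma \ref{fold}, the class is realized on $U^c$, a contradiction.

For $t'$ close to $t$, the map $g_{t'}|_U$ is homotopic to $g_t|_U$ inside $g_t(U^1)$. The lemma follows in finitely many steps.
\end{proof}

The last step is modeled on the familiar argument in planar percolation that an open path and a dual path cannot cross.

\begin{proposition}\label{unlinked}
Suppose that $2i<n$. Let $O\subset\R^i$ be a compact smooth domain. If $(f\colon\partial O\to S,\ \lambda)$ is realized, then $\lambda[\partial O]=0$.
\end{proposition}

\begin{proof}
After a perturbation, $f$ is a smooth embedding, and $\lambda$ is realized on a tubular neighborhood $U$ of its image. Let $D\subset\R^i$ be a ball containing $O$, and embed $D\times D\subset\R^{2i}$ in $S$ in the standard way.

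Since $n-1\geq2(i-1)+2$, any two embeddings of $\partial O$ in $S$ are ambient isotopic. So each of $\partial O\times D$ and $D\times\partial O$ can be carried into $U$ by an ambient isotopy which takes its core to $f$. By Lemma \ref{isotopy}, the pullback of $\lambda$ is realized on each of them. By Lemma \ref{transfer}, there is a character $\varphi$ which realizes the first while $-\varphi$ realizes the second.

The two limit sets $\Lambda$ and $\Lambda'$ are disjoint, since no ray is ascending for both $\varphi$ and $-\varphi$. The two classes restrict to
\[
H^i(O\times O,\ (O\times O)-\Lambda)\quad\text{and}\quad H^i(O\times O,\ (O\times O)-\Lambda'),
\]
so their cup product is zero. On the other hand, relative to $\partial O\times O$ and $O\times\partial O$ they are $\delta\lambda\times1$ and $1\times\delta\lambda$. Their product evaluates to $\pm\lambda[\partial O]^2$ on the fundamental class of $O\times O$.
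\end{proof}

\section{Vanishing below the middle dimension}\label{vanishing}

Let $C(X)$ be the chain complex of a triangulation of $X$.

\begin{theorem}\label{dense}
Suppose that $2j+2\leq n$. Every open subset of $\V$ which meets $\V_w$ contains a character $\varphi\in\V_w$ with
\[
H_i(C(X);\Z,\pm\varphi)=0\qquad\text{for }i\leq j.
\]
\end{theorem}

\begin{proof}
We induct on $j$, the case $j=-1$ being empty. At each stage we first prove the following.

{\bf Claim:} $H_j(\Gamma;D_{\F\Gamma})=0$ for every prime field $\F$.

This is clear for $j=0$. Suppose that it fails for some $j\geq1$. Over $D_{\F\Gamma}$ there are then a cocycle (a row) and a cycle (a column) of degree $j$ whose product is $1$. Expand them for a character $\varphi$ which satisfies the theorem for $j-1$; such characters form a nonempty open set. Let $h$ be a height for $\varphi$.

Taking the row and the column at the identity, we get a tame cocycle $\alpha$ and a locally finite cycle $c$ with $\alpha(c)=1$. Only finitely many simplices of $c$ lie above any given height. The support of $\alpha$ lies in a cone
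\[
Z=\{x\in X:\ [o,x]\text{ is }L\text{-ascending}\}.
\]
For large $t$, the set $X_t=\{h\leq-t\}$ misses $Z$. Truncating $c$ shows that the linking class of $\alpha$ in $\tilde H^{j-1}(X_t;\F)$ is nonzero for all large $t$.

By the inductive hypothesis and the Bieri--Renz criterion \cite{BR} (see also \cite[Section 5]{Fisher}), the inverse sequence $\tilde H_i(X_t;\Z)$ is pro-zero for $i\leq j-2$. By universal coefficients, the linking class is therefore nonzero on an integral cycle in each $X_t$.

We claim that, for fixed large $t$, it is nonzero on the image of $[\partial O]$ under some map $\partial O\to X_t$, where $O\subset\R^j$ is a compact domain. For $j=1$, take $O$ to be an interval. For $j\geq2$, the sequence $X_t$ is pro-connected, so the sequence of suspensions $\Sigma X_t$ is pro-simply connected. By the Hurewicz theorem for inverse sequences \cite[Section 4]{AM}, the map $\pi_j(\Sigma X_t)\to H_j(\Sigma X_t;\Z)$ is a pro-isomorphism. So some map $S^j\to\Sigma X_t$ detects the class. Make it transverse to the equator, and let $O$ be the preimage of the upper cone.

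The set $Z$ is closed and star-shaped about $o$. So we can push $\partial O$ radially out to $S$ without meeting $\bar Z$. This contradicts Proposition \ref{unlinked}, and proves the Claim.

We now know that $H_i(\Gamma;D_{\F\Gamma})=0$ for all $i\leq j$ and all $\F$. Expanding a contraction over $\Q$ gives a nonzero $\varphi\in\V_w$ in the given open set which satisfies condition (1) of Proposition \ref{integral}. Rescale it to be integral on a lattice on which it is a combination of wall classes. Condition (2) is Lemma \ref{null}, and condition (3) is the Claim. The proposition gives integral vanishing for a nearby character in $\V_w$. This is an open condition, so we can repeat the argument for the opposite sign.
\end{proof}

\section{Finitely presented kernels}\label{random}

\begin{theorem}\label{hessian}
There is a number $n_0$ such that, if $n\geq n_0$, then there is $\varphi\in\V_w$ for which each of $\pm\varphi$ has a smooth height whose Hessian has at least three negative eigenvalues at every point.
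\end{theorem}

The Hessian of a random harmonic function is a traceless Gaussian matrix. Such a matrix has many eigenvalues of each sign, except with probability $e^{-cn^2}$. We construct a periodic approximation to this function, and then repair the exceptional set.

For a symmetric form $\sA$ on $\R^n$, let $|\sA|$ be the Hilbert--Schmidt norm and let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues. Let $\lambda_i^*$ be the $(i-\frac12)/n$ quantile of the semicircle law on $[-2,2]$, and put
\[
\beta(\sA)=\Big(\frac1n\sum_i(\lambda_i-\lambda_i^*)^2\Big)^{1/2}.
\]
By the Hoffman--Wielandt inequality, $\beta$ is $n^{-1/2}$-Lipschitz. Also $\beta(-\sA)=\beta(\sA)$, and $|\lambda_i|\leq2+\sqrt n\,\beta(\sA)$.

The semicircle law gives mass more than $1/3$ to $[-2,-1/2]$. So for large $n$, if $\beta(\sA)\leq1/20$, then $\sA$ has at least $n/4$ eigenvalues which are at most $-1/4$.

Below, $C_0$ denotes absolute constants, while $C$ and $c$ denote positive constants which may depend on $M$.

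\begin{lemma}\label{gaussian}
Let $n$ be large. For every large $k$ there are a lattice $\Delta$ of index at most $e^{Ck}$ and a centered Gaussian random closed $1$-form $\omega$ on $X/\Delta$, with class in the real span of the wall classes, such that $\sA=\nabla\omega$ has the following properties on $X$. For all symmetric forms $E,E'$ of norm at most $1$:
\begin{enumerate}
\item $\E\,\beta(\sA(x))\leq\frac1{100}$, \quad $\E\langle\sA(x),E\rangle^2\leq\frac3n$, \quad and \quad $\E|\nabla\sA(x)|^2\leq n^{C_0}$;
\item if $1\leq d=d(x,y)\leq k^{2/3}$, then
\[
\big|\E\langle\sA(x),E\rangle\langle\sA(y),E'\rangle\big|\leq n^{C_0}e^{-d}+e^{-ck}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be the signed distance to a co-oriented hyperplane $W$, and let $\mathsf g$ be the metric. Put $\omega_W=\cosh^{-n}r\,dr$. Then
\[
\sA_W=\nabla\omega_W=a(r)\big(\mathsf g-(n+1)\,dr^2\big),\qquad a(r)=\cosh^{-n}r\,\tanh r,
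\]
and $|\nabla\sA_W|\leq n^{C_0}\cosh^{-n}r$.

\emph{The invariant model.} Seen from a point $x$, a hyperplane is given by $r\in\R$ and a unit vector $\theta$. The invariant measure on hyperplanes is $d\mu=\kappa\cosh^{n-1}r\,dr\,d\theta$, where $d\theta$ is the uniform probability measure. Consider the Gaussian field with covariance
\[
\int\sA_W(x)\otimes\sA_W(y)\,d\mu(W).
\]
By rotational symmetry, its traceless part at a point is isotropic. Choose $\kappa$ so that this part has variance $2/n$ in each unit direction. We have $|\sA_W|^2=(n^2+n-1)a^2$ and $\int a^2\cosh^{n-1}r\,dr\asymp n^{-3/2}$, so $\kappa\asymp\sqrt n$. Since $\operatorname{tr}\sA_W=-a$, the trace has variance $O(1/n)$. By Wigner's theorem, $\E\beta\to0$ as $n\to\infty$. So (1) holds for this field, with room to spare.

The signed distance $r'$ from $y$ to the same hyperplane satisfies
\[
\sinh r'=\sinh r\cosh d-\theta_1\cosh r\sinh d .
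\]
The coordinate $\theta_1$ has density at most $\sqrt n$. So the average of $|a(r')|$ over $\theta$ is at most $\pi\sqrt n/\sinh d$. Since $\int|a|\cosh^{n-1}r\,dr\leq\pi$, we get (2), without the last term.

\emph{Approximation by walls.} Let $G=\operatorname{Isom}^+(X)$. Apply \cite[Theorem 1.1]{COU} to the spin group of $q$. We get an arithmetic group $\Pi<G$ commensurable with $\Gamma_*$, and an isometry $\sigma$ defined over $\mathbf k$, whose Hecke operator has norm less than $1$ on the functions of mean zero in $L^2(\Pi\backslash G)$.

Let $\mu_0$ be the counting measure on a $\Pi$-orbit of walls, scaled so that its average over $G/\Pi$ is $\mu$. Let $\mu_{k+1}$ be the average of $g\mu_k$ over $g\in\Pi\sigma\Pi/\Pi$. For a function $F$ on hyperplanes, the function $g\mapsto\int F(g^{-1}W)\,d\mu_k(W)$ on $\Pi\backslash G$ is obtained from the one for $\mu_0$ by $k$ Hecke averages. These do not increase the Lipschitz constant, and they converge exponentially in $L^2$. So they converge exponentially in the uniform norm.

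For $F=\sA_W(x)\otimes\sA_W(y)$, using a frame at $x$ as base point of $G$, the initial $C^1$ norm is at most $Ce^{Cd}$. Hence, for $d\leq k^{2/3}$, replacing $\mu$ by $\mu_k$ changes the covariance by $O(e^{-ck})$. The same holds for $\int|\nabla\sA_W|^2\,d\mu$.

\emph{The lattice.} We use Millson's argument \cite{Millson}. There is a fixed integer $e$ such that every wall in the support of $\mu_k$ is $v^\perp$, with $e^kv$ integral and $q(v)$ a fixed number. Let $\Delta$ consist of the integral elements of $\Gamma_*$ congruent to the identity modulo $\ell e^{2k}$, where $\ell=10^k$. Its index is at most exponential in $k$.

For $\gamma\in\Delta$, the algebraic integer $\langle\gamma v,v\rangle-q(v)$ is divisible by $\ell$. At the definite places it is bounded, and it vanishes only if $\gamma v=v$. So if $\gamma v\neq v$, its absolute value at the remaining place is at least $c\ell$. Thus $\Delta$ does not reverse any of these walls, and distinct $\Delta$-translates of one of them are at distance at least $k$.

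Choose $\Delta$-invariant co-orientations, and independent standard Gaussians $\xi_W$, one for each $\Delta$-orbit. Put
\[
\omega=\sum_W\xi_W\,\mu_k(\{W\})^{1/2}\,\omega_W .
\]
Both the $\mu_k$-mass of the walls within distance $r$ of a point, and the number of them in a single $\Delta$-orbit, are at most $C\exp((n-1)r)$. So the sum converges, and its class is a real combination of wall classes. The same bounds show that, for $d\leq k^{2/3}$, pairs of distinct walls in one orbit contribute $O(\exp(-k/4))$ to the covariances. The remaining terms give the integrals against $\mu_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hessian}]
We take $n$ larger than an absolute constant, and then $k$ large in terms of $M$. Put
\[
\delta=e^{-\sqrt n},\qquad R_j=300^{j+1}\sqrt n\quad(j\geq-1),\qquad \nu=300^2 .
\]
Let $\mathcal N\subset X$ be the preimage of a maximal $\delta$-separated subset of $X/\Delta$. It has at most $e^{Ck}$ orbits. A ball of radius $R\geq2\sqrt n$ contains at most $e^{2nR}$ of its points. For $y\in\mathcal N$, let
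\[
b(y)=20\sup_{d(x,y)\leq\delta}\beta(\sA(x)).
\]
Apply Dudley's bound to the entries of $\sA$ in a radially parallel frame. By Lemma \ref{gaussian}(1), the expected oscillation of $\sA$ on this ball is at most $n^{C_0}\delta$. Hence $\E\,b(y)\leq1/2$.

\emph{The bad sets.} Let $B_0=\{y\in\mathcal N:b(y)\geq1\}$. Let $B_{j+1}$ consist of those $y\in\mathcal N$ for which either
\begin{itemize}
\item $b(y)\geq\nu^{j+1}$, or
\item the ball of radius $2R_j$ about $y$ contains $\nu$ points of $B_j$ which are pairwise more than $10R_{j-1}$ apart.
\end{itemize}
Let $J$ be the least integer with $\nu^J>Ck$, so that $R_J=O(\sqrt k)$.

{\bf Claim:} With positive probability, $B_J$ is empty.

A point of $B_J$ is the root of a tree in which each vertex of level $j$ either is a leaf with $b\geq\nu^j$, or has $\nu$ children of level $j-1$ as above. There are at most $\nu^J$ leaves, and the sum of $b$ over the leaves is at least $\nu^J$. For a given root, the logarithm of the number of possible trees is at most
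\[
1+\sum_{j<J}\nu^{J-j}(4nR_j+1)\leq C_0n^{3/2}\nu^J .
\]

Fix one tree. The leaves below a vertex of level $j$ are within $3R_{j-1}$ of it. So two leaves whose last common ancestor has level $j+1$ are at least $4R_{j-1}$ apart. Given one leaf, there are at most $\nu^{j+1}$ such others. Choose points $x_s$ within $\delta$ of the leaves, and forms $E_s$ of norm at most $1$. By Lemma \ref{gaussian},
\[
\E\Big(\sum_s\langle\sA(x_s),E_s\rangle\Big)^2
\leq\nu^J\Big(\frac3n+\sum_{j\geq0}\nu^{j+1}n^{C_0}e^{-3R_{j-1}}+\nu^Je^{-ck}\Big)\leq\frac{5\nu^J}n .
\]
It follows that the sum of $b$ over the leaves is a Lipschitz function of $\xi$, whose Lipschitz constant has square at most $2000\,\nu^J/n^2$. Its mean is at most $\nu^J/2$. By Gaussian concentration, it reaches $\nu^J$ with probability at most $\exp(-n^2\nu^J/16000)$.

For large $n$, summing over trees bounds the probability that a given point lies in $B_J$ by $\exp(-\nu^J)$. Summing over the orbits of $\mathcal N$ proves the Claim. Fix $\xi$ with $B_J$ empty.

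\emph{The repair.} We add bump functions whose Hessians have few positive directions, as is done in the construction of $q$-convex functions in complex analysis. Let $s=n/10$ and $r=d(\cdot,y)$. The function $U_y=\cosh^{-s}r$ satisfies
\[
\Hess U_y=-sU_y\big(\mathsf g-(s+1)\tanh^2r\,dr^2\big).
\]
Fix a smooth function $\zeta\colon\R\to[0,1]$ which is $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Define the $\Delta$-invariant function
\[
u=\sum_{j<J}\ \sum_{y\in B_j}e^{5nR_{j-1}}\,\zeta\big(d(\cdot,y)-R_j\big)\,U_y .
\]
At a point $x$ we have
\[
\Hess u=-su\big(\mathsf g-(s+1)Q\big)+\sum_{j<J}\mathcal E_j ,
\]
where $Q\geq0$ has trace at most $1$, and the cutoff errors satisfy
\[
\|\mathcal E_j\|\leq C_0\,n\,e^{5nR_{j-1}}\cosh^{-s}(R_j)\ \#\{y'\in B_j:\ d(x,y')\leq R_j+1\}.
\]
The first term of $\Hess u$ is at most $-\frac s2u\,\mathsf g$ on a subspace $T\subset T_xX$ of codimension at most $2(s+1)=n/5+2$.

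Choose $y\in\mathcal N$ within $\delta$ of $x$. We always have $\|\mathcal E_j\|\leq e^{3nR_j}$. If $y\notin B_{j+1}$, the points being counted lie in $\nu$ balls of radius $10R_{j-1}$. Since $sR_j=30nR_{j-1}$, we then have $\|\mathcal E_j\|\leq e^{-nR_{j-1}}$.

Suppose that $y$ lies in no $B_j$. Then the errors total less than $1/8$, and each of $\pm\sA(x)$ is at most $-\frac14\mathsf g$ on a subspace of dimension at least $n/4$. This subspace meets $T$ in dimension at least $n/20-2\geq3$, and $\pm\sA+\Hess u$ is negative definite on the intersection.

Otherwise, let $l<J$ be the largest index with $y\in B_l$. The errors with $j\geq l$ are small. Those with $j<l$ total at most $e^{4nR_{l-1}}$. Since $y\notin B_{l+1}$, we have $\|\sA(x)\|\leq2+\sqrt n\,\nu^{l+1}$. All of these are dominated by $u(x)\geq\frac12e^{5nR_{l-1}}$. So $\pm\sA+\Hess u$ is negative definite on $T$.

Thus the primitives of both forms $\pm\omega+du$ have the required Hessians. Since $X/\Delta$ is compact, this survives a small change of $\xi$ which makes $[\omega]$ a rational combination of wall classes.
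\end{proof}

\begin{cor}\label{fp}
For $n\geq n_0$, there is an open subset of $\V$, meeting $\V_w$, all of whose elements are nonzero and have finitely presented kernel on each lattice where they are defined.
\end{cor}

\begin{proof}
Perturb the two heights of Theorem \ref{hessian} to be Morse. Their critical points have index at least $3$; in particular $\varphi\neq0$. So $X$ is obtained from any regular sublevel set by attaching cells of dimension at least $3$, and these sublevel sets are simply connected. Hence $\pm\varphi$ lie in the homotopical invariant $\Sigma^2$. By Renz's theorem \cite{Renz}, this is an open condition, and for a rational character it is equivalent to finite presentability of the kernel.
\end{proof}

\section{Conclusion}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{FP}]
Take $\varphi$ from Theorem \ref{dense}, with $j=\lfloor n/2\rfloor-1$. The kernel of an integral character is of type $FP_j$ over $\Z$ if and only if the integral Novikov homology vanishes in degrees at most $j$ for both signs \cite{BR,Fisher}. If $n\geq n_0$, take $\varphi$ in the open set of Corollary \ref{fp}. A finitely presented group of type $FP_j$ is of type $F_j$.
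\end{proof}

For the other theorems we need the following result of Pajitnov \cite{Pajitnov}, in the form proved by Sch\"utz \cite{Schutz}. Torsion is taken modulo the units $\pm\gamma$ and $1+a$ with $a$ positive. By Gaussian elimination, a matrix $1+P$ with $P$ positive has trivial torsion.

\begin{theorem}\label{surgery}
Let $M'$ be a closed connected smooth manifold of dimension $n\geq6$, and let $\varphi\colon\pi_1M'\to\Z$ be an epimorphism with finitely presented kernel. Suppose that the chain complex of $M'$ over the Novikov ring is simple homotopy equivalent to a finitely generated based free complex $C'$, concentrated in degrees $2,\dots,n-2$. Then $\varphi$ is induced by a Morse map $M'\to S^1$ with exactly $\operatorname{rank}C'_i$ critical points of index $i$, for each $i$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{even} and \ref{odd}]
Let $m=\lfloor n/2\rfloor$. By Theorem \ref{dense}, the open set of Corollary \ref{fp} contains a character $\varphi$ with $H_i(C(X);\Z,\pm\varphi)=0$ for $i<m$. By Poincar\'e duality, the Novikov complex of $\varphi$ has a contraction in degrees less than $m$ and in degrees greater than $n-m$. We may take these contractions to be tame.

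The usual trading of cells replaces the lowest module of the complex by a summand two degrees higher, or the highest by a summand two degrees lower, without changing the simple homotopy type. If $n$ is odd, we arrive at a complex in degrees $m$ and $m+1$, and Theorem \ref{surgery} gives Theorem \ref{odd}.

Suppose now that $n=2m$. We arrive at a complex in degrees $m-1$ and $m$, with surjective boundary map. This map is an $(a+\chi)\times a$ matrix $V$ with a left inverse $B$, where $\chi=|\chi(X/\Gamma)|$. Passing to a smaller lattice, we may assume that $\chi\geq2$. The kernel of $V$ is stably free, and we must reduce $a$ to zero. We do this by a stable range argument in the manner of Bass \cite{Bass}.

We will perturb $\varphi$ and pass to smaller lattices a finite number of times. All the matrices involved are tame, so small perturbations preserve the simple homotopy equivalences already constructed. They also keep us in the open set of Corollary \ref{fp}. If the current lattice has index $b$ in $\Gamma$, all ranks have been multiplied by $b$. It suffices to show how to cancel $b$ columns, since we can then repeat the process $a$ times.

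We may add to $V$ any tame matrix $Z$ supported at sufficiently high values of $\varphi$. Indeed, $V+Z=(1+ZB)V$, and $ZB$ is positive. So we may assume that $V$ has entries in the group ring. It has at least $3b$ rows. Let $v_1,v_2,v_3$ be the top three $b\times b$ blocks in its first $b$ columns.

Choose a group element $t$ with $\varphi(t)>0$, and replace $v_1$ by $v_1+t^LI$ with $L$ large. Its highest term is now $t^LI$, so it is invertible over the Hughes-free division ring in every characteristic. By Proposition \ref{expand}, after perturbing $\varphi$ we may assume that $v_1$ is also invertible over the rational Novikov ring. Rescale the new $\varphi$ to be onto $\Z$, let $K$ be its kernel, and choose a new $t$ with $\varphi(t)=1$.

The cokernel $H$ of $v_1$ over $D_{\Q K}[t^{\pm1}]$ has finite dimension over $D_{\Q K}$. For any $L$, finitely many $t$-translates of the rows of $t^LI$ form a basis of $H$. The corresponding translates of the rows of $v_2+\lambda t^LI$ also form a basis, for all but finitely many integers $\lambda$. This is because a square matrix over a division ring has only finitely many central eigenvalues. Replace $v_2$ by such a matrix, with $L$ large.

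The two-term complex $(\Z\Gamma)^{2b}\to(\Z\Gamma)^b$ given by $v_1$ and $v_2$, over the current lattice, now satisfies the three conditions of Proposition \ref{integral} with $j=0$. So after one more perturbation, the matrix formed by these two blocks has a tame left inverse over the integral Novikov ring. Row operations then change $v_3$ to the identity. Further row and column operations split off this identity block, and we cancel it. The remaining matrix still has a left inverse.

After $a$ rounds we are left with a based free module in degree $m$. Its rank is the absolute value of the Euler characteristic of the final cover, and Theorem \ref{surgery} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{handles}]
Let $M_d$ be the $d$-fold cyclic cover determined by the map of Theorem \ref{even}. Cut $M_d$ along one lift of a regular level set. The resulting cobordism has $|\chi(M_d)|$ critical points. Closing it up requires a number of handles which depends only on the level set.
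\end{proof}

\end{document}
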